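# The space of orthonormal wavelets is homeomorphic to Hilbert space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the wavelet connectivity problem: the orthonormal wavelets form a path-connected subset of $L^2(\mathbb R)$. More strongly, for every expansive integer dilation of $\mathbb R^n$ and every finite number of generators, the orthonormal wavelets and the Parseval wavelets each form a space homeomorphic to $\ell^2$. The proof uses a sharp bound on the dimension function of an arbitrary Parseval wavelet. We also show that the Riesz wavelets form a dense contractible set.

## 1. Introduction

Let $A$ be an $n\times n$ integer matrix whose eigenvalues all have modulus greater than 1. Put $B=A^{T}$ and $q=|\det A|\ge2$. Fix $L\ge1$ and let $\mathcal H=L^2(\mathbb R^n;\mathbb C^L)$. A tuple $(\psi_1,\dots,\psi_L)\in\mathcal H$ generates the system
$$\psi_{l,j,k}(x)=q^{j/2}\psi_l(A^jx-k),\qquad 1\le l\le L,\quad j\in\mathbb Z,\quad k\in\mathbb Z^n .$$
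Let $\mathcal O$, $\mathcal P$ and $\mathcal R$ be the sets of tuples for which this system is, respectively, an orthonormal basis, a Parseval frame and a Riesz basis of $L^2(\mathbb R^n)$. All three carry the norm topology. The classical case is $n=L=1$, $A=2$.

### Previous results

Whether $\mathcal O$ is path-connected was asked in the 1990s by Dai and Larson [DL] and by Weiss and his collaborators. The question, its versions for $\mathcal P$ and $\mathcal R$, and the density of $\mathcal R$ are listed as open in [La] and [BR2]. To my knowledge they have remained open even in the classical case, where the best results are the following.

- The orthonormal wavelets that come from a multiresolution analysis are path-connected (Wutam Consortium [W]). So are those whose Fourier transform is an indicator function (Speegle [S]).
- Large subclasses of $\mathcal P$, defined by multiresolution or spectral conditions, are path-connected ([PSWX], [GHSSWW]).
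- The larger set of all frame wavelets is path-connected and dense (Bownik [B2]).
- Generators of Riesz bases are dense if the dilation and the lattice are allowed to vary (Cabrelli and Molter [CM]).

### New results

**Theorem A.** *The spaces $\mathcal O$ and $\mathcal P$ are absolute retracts, and both are homeomorphic to $\ell^2$. In particular, they are path-connected, locally path-connected and contractible.*

**Theorem B.** *There is a continuous map $(s,F)\mapsto\Gamma_s(F)$ from $[0,1]\times\mathcal H$ to $\mathcal H$ such that $\Gamma_0=\mathrm{id}$ and $\Gamma_s(\mathcal H)\subset\mathcal R$ for all $s>0$. In particular, $\mathcal R$ is dense in $\mathcal H$ and contractible.*

The Parseval case of Theorem A rests on the next result. Let $V$ be the *space of negative dilates*, the closed span of the $\psi_{l,j,k}$ with $j<0$.

**Theorem C.** *For every element of $\mathcal P$, the dimension function $d$ of the shift-invariant space $V$ satisfies*
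$$\int_{\mathbb R^n/\mathbb Z^n}d\le \frac{L}{q-1}.$$

It is well known that equality holds on $\mathcal O$. Baggett asked whether the dilates of $V$ intersect trivially for every Parseval wavelet. Bownik and Rzeszotnik [BR1] proved this when $d\not\equiv\infty$, and Theorem C shows that their hypothesis always holds. An affirmative answer to Baggett's question in the classical case was announced by Dai [D]. We do not use that work: what we need, and claim as new, is the bound on $d$.

### Method

The starting point is the work of Dutkay and Røysland [DR]. From a matrix filter and a positive fixed point of its matrix-valued transfer operator, they build a wavelet representation, described by matrix-valued measures on backward orbits in the torus. Filters are easy to deform. The difficulty is that, after a deformation, these measures can charge backward orbits that do not come from $\mathbb R^n$. Orthonormality in $L^2(\mathbb R^n)$ is then lost.

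We first use the transfer operator to show that every Parseval wavelet has a filter of finite, variable size (§2). We then cut all backward orbits along a set of small measure and attach the cut ends to dilation orbits in $\mathbb R^n$ (§§3–4). The cut leaves finite trees, and different trees may carry the filters of different wavelets. This gives a substitute for convex combinations, from which Theorem A follows (§5).

Filters of variable size go back to [BCM] and [BJMP]. Lemma 3 is a Rokhlin tower argument. Lemma 4 is a version of the Schröder–Bernstein construction of wavelet sets; compare [DLS] and [S].

## 2. The transfer operator and finite filters

### Notation

Let $\mathbb T=\mathbb R^n/\mathbb Z^n$, with Haar probability measure and quotient map $p$. Define $r(p\xi)=p(B\xi)$. The *children* of $\omega\in\mathbb T$ are the $q$ points $\eta$ with $r\eta=\omega$, listed in a fixed Borel order. For a scalar function $f$ put
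$$f^+(\omega)=\sum_{r\eta=\omega}f(\eta),\qquad\text{so that}\qquad \int f^+=q\int f. \tag{1}$$
The map $r$ preserves measure, and for $F\in L^1(\mathbb T)$,
$$\lim_{N\to\infty}\ \sup_{G\subset\mathbb T}\Big|\int_{r^{-N}G}F-|G|\int F\Big|=0. \tag{2}$$
For characters $F$, this holds because $1_G\circ r^N$ has its Fourier coefficients supported in $A^N\mathbb Z^n$ and $\bigcap_N A^N\mathbb Z^n=\{0\}$. The general case follows by density. In particular, $r$ is ergodic.

All sets and fields are Borel. Whenever we discard a null set, we also discard its images under the countable group generated by $B$ and the integer translations.

Let $H_\omega=\ell^2(p^{-1}\omega)$, with standard basis $(e_\xi)$. The map $e_\xi\mapsto e_{B\xi}$ defines a unitary $J:\bigoplus_{r\eta=\omega}H_\eta\to H_\omega$. For a field $S$ of operators on the spaces $H_\omega$, define the *transfer operator*
$$(RS)(\omega)=J\Big(\bigoplus_{r\eta=\omega}S(\eta)\Big)J^* .$$
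In matrix entries, $(RS)(\xi,\xi')=S(B^{-1}\xi,B^{-1}\xi')$ if $\xi-\xi'\in B\mathbb Z^n$, and $(RS)(\xi,\xi')=0$ otherwise.

For a field of maps $\Phi(\omega):\mathbb C^{d(\omega)}\to H_\omega$, write $\Phi[\xi]=e_\xi^*\Phi(p\xi)$ for the row indexed by $\xi$, and put
$$\Phi^+(\omega)=J\bigoplus_{r\eta=\omega}\Phi(\eta):\ \mathbb C^{d^+(\omega)}\to H_\omega .$$
Then $R(\Phi\Phi^*)=\Phi^+(\Phi^+)^*$. Dimension zero is allowed.

We identify $(\psi_1,\dots,\psi_L)\in\mathcal H$ with the field $\Psi(\omega):\mathbb C^L\to H_\omega$ whose rows are $\Psi[\xi]=(\hat\psi_1(\xi),\dots,\hat\psi_L(\xi))$. Here $\hat\psi(\xi)=\int\psi(x)e^{-2\pi ix\cdot\xi}dx$. Thus
$$\|\Psi\|^2=\int_{\mathbb R^n}|\Psi[\xi]|^2d\xi=\int_{\mathbb T}\|\Psi(\omega)\|_{HS}^2\,d\omega .$$

We use the standard characterization of Parseval wavelets ([B1], [Ca]): $\Psi\in\mathcal P$ if and only if, for almost every $\xi$,
$$\sum_{j\in\mathbb Z}|\Psi[B^j\xi]|^2=1, \tag{3}$$
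$$\sum_{j\ge0}\Psi[B^j\xi]\,\Psi[B^j(\xi+k)]^*=0\qquad(k\in\mathbb Z^n\setminus B\mathbb Z^n). \tag{4}$$
An element of $\mathcal P$ lies in $\mathcal O$ if and only if $\|\psi_l\|=1$ for all $l$.

**Lemma 1.** *An element $\Psi\in\mathcal H$ lies in $\mathcal P$ if and only if there is a field $S\ge0$ with $\int\operatorname{tr}S<\infty$ such that, almost everywhere,*
$$RS=S+\Psi\Psi^*,\qquad \lim_{j\to\infty}S(B^{-j}\xi,B^{-j}\xi)=1. \tag{5}$$
*In that case $S\le I$, $\int\operatorname{tr}S=\|\Psi\|^2/(q-1)$, and*
$$S(\xi,\xi')=\sum_{j\ge1}\Psi[B^j\xi]\,\Psi[B^j\xi']^*. \tag{6}$$

*Proof.* For any $\Psi\in\mathcal H$, formula (6) defines a positive field with $\int\operatorname{tr}S=\sum_{j\ge1}q^{-j}\|\Psi\|^2$. For this field, the first equation in (5) is automatic on entries with $\xi-\xi'\in B\mathbb Z^n$, and on the other entries it is (4). The second equation in (5) is (3).

Conversely, let $S$ be any field as in the statement. Then
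$$S(\xi,\xi')=(RS)(B\xi,B\xi')=S(B\xi,B\xi')+\Psi[B\xi]\Psi[B\xi']^* .$$
Iterating gives (6). The remainder tends to zero almost everywhere, because $S\ge0$ and $\int S(B^N\xi,B^N\xi)\,d\xi=q^{-N}\int\operatorname{tr}S$ is summable in $N$.

Finally, (5) gives $S\le R^jS$ for all $j\ge 0$, and the entries of $R^jS$ converge to those of $I$. Testing on finitely supported vectors gives $S\le I$. ∎

**Proof of Theorem C.** Let $S$ be as in Lemma 1. For $\varepsilon>0$, let $N_\varepsilon(\omega)$ be the number of eigenvalues of $S(\omega)$ greater than $\varepsilon$, with multiplicity. It is integrable, since $N_\varepsilon\le\varepsilon^{-1}\operatorname{tr}S$.

By its definition, $(RS)(\omega)$ has exactly $N_\varepsilon^+(\omega)$ eigenvalues greater than $\varepsilon$. By (5), it differs from $S(\omega)$ by an operator of rank at most $L$. The min–max principle gives
$$N_\varepsilon^+\le N_\varepsilon+L .$$
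Integrating and using (1), we get $(q-1)\int N_\varepsilon\le L$. Letting $\varepsilon\downarrow0$ yields
$$\int\operatorname{rank}S\le \frac{L}{q-1}. \tag{7}$$

It remains to recall why $\operatorname{rank}S$ is the dimension function of $V$. The frame operator of the subsystem $j\ge0$ commutes with integer translations. By the Parseval property, so does that of the subsystem $j<0$, and $V$ is the closure of its range. So $V$ is shift-invariant. For $j<0$, each $\psi_{l,j,k}$ is an integer translate of $\psi_{l,j,0}$, so these latter functions generate $V$. The fibre of $V$ at $\omega$ is therefore the closed span of the vectors $(\hat\psi_l(B^j\xi))_{\xi\in p^{-1}\omega}$, $j\ge1$. By (6), this is the range of $S(\omega)$. ∎

**Lemma 2 (filter data).** *For each $\Psi\in\mathcal P$ there are an integrable function $d:\mathbb T\to\{0,1,2,\dots\}$, contractions $\Phi(\omega):\mathbb C^{d(\omega)}\to H_\omega$, and matrices $M(\omega)$ of size $d^+(\omega)\times(d(\omega)+L)$, such that*
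$$(\Phi\ \ \Psi)=\Phi^+M,\qquad MM^*=I. \tag{8}$$
*In particular $d^+\le d+L$. If $\Psi\in\mathcal O$, then $d^+=d+L$ and $M$ is unitary.*

*Proof.* Let $d=\operatorname{rank}S$, which is integrable by (7). Applying Gram–Schmidt to the columns of $S(\omega)$ gives a measurable isometry $O(\omega)$ from $\mathbb C^{d(\omega)}$ onto the range of $S(\omega)$. Then $\Phi=S^{1/2}O$ is an injective contraction with $\Phi\Phi^*=S$.

By (5), $(\Phi\ \Psi)(\Phi\ \Psi)^*=\Phi^+(\Phi^+)^*$. Hence $(\Phi\ \Psi)$ and $\Phi^+$ have the same range. Since $\Phi^+$ is injective, there is a unique $M$ with $(\Phi\ \Psi)=\Phi^+M$, and it satisfies $MM^*=I$.

If $\Psi\in\mathcal O$, then $\int d\ge\int\operatorname{tr}S=L/(q-1)$. By (1), the nonnegative function $d+L-d^+$ has integral at most $0$, so it vanishes. ∎

The Gram matrix $h=\Phi^*\Phi$ satisfies $h(\omega)=\sum_{r\eta=\omega}m(\eta)^*h(\eta)m(\eta)$, where the $m(\eta)$ are the blocks in the first $d(\omega)$ columns of $M(\omega)$. Up to normalization, this is the fixed point equation of [DR].

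## 3. Cutting sets and transversals

Let $u:\mathbb T\to(0,1]$ be the first coordinate.

**Lemma 3.** *There is a function $\theta:\mathbb T\to(0,1]$, all of whose level sets are null, with the following property. For each $t\in(0,1]$ there is an $N(t)$ such that every orbit segment $\omega,r\omega,\dots,r^{N(t)-1}\omega$ meets $E_t=\{\theta\le t\}$. This holds outside a null set independent of $t$.*

Since $\theta>0$, we have $|E_t|\to0$ as $t\to0$.

*Proof.* For $k\ge0$ choose a set $F_k$ of measure $2^{-k}$. By ergodicity, $h_k(\omega)=\min\{i\ge0:r^i\omega\in F_k\}$ is finite almost everywhere. Let $G_k=\{h_k\equiv0 \bmod 2^k\}$, so that $G_0=\mathbb T$. Since $h_k(r\omega)=h_k(\omega)-1$ whenever $h_k(\omega)>0$, every orbit segment of length $2^k$ meets $G_k$.

The inclusion $\{h_k=i+1\}\subset r^{-1}\{h_k=i\}$ shows that $|\{h_k=i\}|$ is nonincreasing in $i$. Hence $|G_k|\le|F_k|+2^{-k}=2^{1-k}$. By Borel–Cantelli, $k(\omega)=\max\{k:\omega\in G_k\}$ is finite almost everywhere. Put $\theta(\omega)=2^{-k(\omega)}u(\omega)$. Its level sets are null, and $G_k\subset E_t$ whenever $2^{-k}\le t$. ∎

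A *dilation orbit* is a set $\{B^j\xi:j\in\mathbb Z\}$ with $\xi\neq0$. A set is *thin* if it meets each dilation orbit at most once. It is a *transversal* if it meets almost every dilation orbit exactly once.

Choose a norm in which $B^{-1}$ is a strict contraction. Let $U$ be an open ball about $0$ in this norm, so small that $p$ is injective on $U$. For each $\xi\ne0$, the set $\{j:B^j\xi\in U\}$ has the form $\{j\le j_0\}$. So $\Omega=U\setminus B^{-1}U$ is a transversal. It has nonempty interior and null boundary.

Choose disjoint balls $O_1,O_2,\dots$ in $\Omega$. Choose $j_i\ge1$ so that $B^{j_i}O_i$ contains a translate $Q_i$ of $[-\frac12,\frac12)^n$. The cubes $Q_i$ are disjoint, and their union is thin and misses $U$.

Give $\mathbb T\times\mathbb N$ the product of Haar measure and counting measure. A *lift* of a set $Y\subset\mathbb T\times\mathbb N$ is an injective map $w:Y\to\mathbb R^n$ with $pw(\omega,i)=\omega$. Lifts preserve measure, because they are piecewise integer translations. The *standard lift* sends $(\omega,i)$ to the point of $Q_i$ over $\omega$.

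**Lemma 4.** *Let $Y\subset\mathbb T\times\mathbb N$ have finite measure. Let $\kappa$ be a lift of $Y$ whose range is thin and misses $U$. Let $Z\subset U$ be a transversal with $Y_0:=pZ\times\{1\}\subset Y$.*

*Define $\sigma:Y\to Y_0$ by $\sigma(y)=(p\zeta,1)$, where $\zeta$ is the point of $Z$ on the dilation orbit of $\kappa(y)$. Put*
$$C=\bigcup_{k\ge0}\sigma^k(Y\setminus Y_0),\qquad 
w(y)=\begin{cases}\kappa(y),&y\in C,\\ \zeta,&y=(p\zeta,1)\notin C,\ \zeta\in Z.\end{cases}$$
*Then:*

1. *$w$ is a lift of $Y$, and $w(Y)$ is a transversal.*
2. *For almost every $y$, the chain $y,\sigma^{-1}y,\sigma^{-2}y,\dots$ stops after finitely many steps, and $y\in C$ if and only if its last term is not in $Y_0$.*

*Proof.* The map $\sigma$ is injective, because $\kappa$ is injective with thin range and $p$ is injective on $U$. The map $w$ is injective because $\kappa(Y)$ misses $U$.

Let $\zeta\in Z$. Its orbit meets $\kappa(C)$ if and only if $(p\zeta,1)\in\sigma(C)=C\cap Y_0$, and then it does so exactly once. It meets $w(Y\setminus C)$ if and only if $(p\zeta,1)\notin C$, again exactly once. This proves (1).

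The point of $Z$ on the orbit of $\kappa(y)$ is $B^{-j}\kappa(y)$ for some $j\ge1$. Hence $|\sigma(G)|\le|G|/q$ for all $G\subset Y$, and $\bigcap_k\sigma^k(Y)$ is null. So almost every chain stops. A point of $Y\setminus Y_0$ has no preimage, so it can occur only as the last term. This proves (2). ∎

Take $Y=\mathbb T\times\{1,\dots,L\}$ and $Z=\Omega$. Each set $W_l=w(\mathbb T\times\{l\})$ then tiles $\mathbb R^n$ by integer translations, and the sets $B^jW_l$ partition $\mathbb R^n$. So $\hat\psi_l=1_{W_l}$ defines an element of $\mathcal O$. In particular, $\mathcal O$ and $\mathcal P$ are nonempty.

## 4. Gluing wavelets

Let $\mathcal X$ denote either $\mathcal O$ or $\mathcal P$. Let $\Delta_m$ be the simplex of probability vectors $\lambda=(\lambda_1,\dots,\lambda_m)$.

**Proposition 5.** *To each list $\Psi_1,\dots,\Psi_m\in\mathcal X$, with filter data $(d_a,\Phi_a,M_a)$ as in Lemma 2, one can assign a map $\Theta:(0,1]\times\Delta_m\to\mathcal X$, $(t,\lambda)\mapsto\Theta_{t,\lambda}$, such that:*

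*(a) $\Theta$ is continuous;*

*(b) if $\lambda_a=0$, then $\Theta_{t,\lambda}$ does not change when $\Psi_a$ and $\lambda_a$ are deleted;*

*(c) for every $\Psi\in\mathcal H$,*
$$\limsup_{t\to0}\ \sup_{\lambda\in\Delta_m}\|\Theta_{t,\lambda}-\Psi\|\le\max_a\|\Psi_a-\Psi\| .$$

*Proof.* Fix $(t,\lambda)$ and write $E=E_t$. Put
$$\bar d=\sum_a d_a,\qquad \delta=\delta(t)=\int_E(\bar d+L).$$
These two quantities are used only in estimates. Note that $|E|\le\delta$, and that $\delta\to0$ as $t\to0$.

**Step 1: labels.** Let $\rho(\omega)$ be the first point of $r\omega,r^2\omega,\dots$ that lies in $E$. The *label* $\alpha(\omega)$ is the index $a$ for which
$$\lambda_1+\dots+\lambda_{a-1}<u(\rho(\omega))\le\lambda_1+\dots+\lambda_a .$$
The children of any $\omega$ share a label. If $\omega\notin E$, it is the label of $\omega$.

Let $d,\Phi,M,\Psi^\sharp$ be the fields that agree at $\omega$ with $d_a,\Phi_a,M_a,\Psi_a$ for $a=\alpha(\omega)$. Then $d\le\bar d$ and $d^+\le\bar d+L$ everywhere. Moreover,
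$$(\Phi\ \ \Psi^\sharp)=\Phi^+M\quad\text{and}\quad d^+\le d+L\qquad\text{off }E. \tag{9}$$
If $\mathcal X=\mathcal O$, then $d^+=d+L$ off $E$.

**Step 2: a new filter.** We define an integer-valued function $c$ with $0\le c\le d$.

- If $\omega\in E$, put $c(\eta)=0$ for every child $\eta$ of $\omega$.
- If $\omega\notin E$ and $c(\omega)$ is known, distribute $\min(d^+(\omega),c(\omega)+L)$ units among the children. Do this in order, filling each child $\eta$ up to $d(\eta)$ before moving to the next. Let $c(\eta)$ be the amount that $\eta$ receives.

This defines $c(\eta)$ by induction on the number of steps from $\eta$ to $\rho(\eta)$. We have
$$c^+=0\ \text{ on }E,\qquad c^+=\min(d^+,c+L)\ \text{ off }E. \tag{10}$$

Call $\omega$ *intact* if $\omega\notin E$ and $c(\omega)=d(\omega)$. By (9) and (10), each child $\eta$ of an intact point has $c(\eta)=d(\eta)$. So each such child is intact or lies in $E$.

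For $\omega\notin E$, define a matrix $M'(\omega)$ of size $c^+(\omega)\times(c(\omega)+L)$. It is $M(\omega)$ if $\omega$ is intact, and $(I\ \ 0)$ otherwise. Its rows are orthonormal. If $\mathcal X=\mathcal O$, it is square and hence unitary.

**Step 3: data on the cut.** Let $Z$ consist of the last point of each dilation orbit in $U\cap p^{-1}E$:
$$Z=\{\zeta\in U\cap p^{-1}E:\ B^j\zeta\notin U\cap p^{-1}E\text{ for all }j\ge1\}.$$
By Lemma 3, $Z$ is a transversal. For $\omega\in E$ put
$$b(\omega)=\begin{cases}c(\omega)+L,&\mathcal X=\mathcal O,\\ 1_{pZ}(\omega),&\mathcal X=\mathcal P.\end{cases}$$
Let $Y=\{(\omega,i):\omega\in E,\ 1\le i\le b(\omega)\}$, so that $|Y|\le\delta$. Apply Lemma 4 with the standard lift $\kappa$. This gives $C$, $w$ and a transversal $W=w(Y)$. If $\mathcal X=\mathcal P$, then $C=\emptyset$ and $W=Z$.

For $\omega\in E$, we define a matrix $\Lambda(\omega)$ of size $b(\omega)\times(c(\omega)+L)$ with orthonormal rows.

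- Suppose $\omega=p\zeta$ with $\zeta\in Z$. Let $x$ consist of the first $c(\omega)$ entries of $\Phi[\zeta]$, so that $|x|\le1$. The first row of $\Lambda(\omega)$ is
$$\big(x,\ \sqrt{1-|x|^2},\ 0,\dots,0\big).$$
If $\mathcal X=\mathcal O$, complete it to a unitary matrix by Gram–Schmidt with the standard basis.
- Suppose $\omega\notin pZ$. Then $\Lambda(\omega)$ is the identity if $\mathcal X=\mathcal O$, and has no rows if $\mathcal X=\mathcal P$.

**Step 4: the new wavelet.** Define $\Phi'(\omega):\mathbb C^{c(\omega)}\to H_\omega$ and $\Theta(\omega):\mathbb C^L\to H_\omega$ by
$$(\Phi'\ \ \Theta)(\omega)=\begin{cases}\big(e_{w(\omega,1)}\ \cdots\ e_{w(\omega,b(\omega))}\big)\,\Lambda(\omega),&\omega\in E,\\[2pt] (\Phi')^+(\omega)\,M'(\omega),&\omega\notin E.\end{cases} \tag{11}$$
The first line is zero when $b(\omega)=0$. By Lemma 3, every chain of successive children reaches $E$ within $N(t)$ steps, so the recursion terminates. Put $\Theta_{t,\lambda}=\Theta$. Property (b) holds because a label $a$ with $\lambda_a=0$ never occurs.

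We check that $\Theta\in\mathcal X$. Induction along (11) gives three facts:

- $(\Phi'\ \Theta)(\omega)$ is a contraction, so $\|\Theta(\omega)\|_{HS}^2\le L$;
- it is an isometry if $\mathcal X=\mathcal O$;
- its rows vanish outside $\bigcup_{j\ge0}B^jW$.

Let $D=\bigcup_{j\ge1}B^{-j}W$, a set of finite measure. Regard indicator functions as fields of diagonal projections, and put
$$S'=\Phi'\Phi'^*+1_D .$$
Then $\int\operatorname{tr}S'\le\int\bar d+|D|<\infty$. Since $W$ is a transversal, $R1_D=1_D+1_W$. We also have
$$R(\Phi'\Phi'^*)+1_W=\Phi'\Phi'^*+\Theta\Theta^* .$$
Indeed, off $E$ the field $1_W$ vanishes and $M'M'^*=I$. On $E$ the field $R(\Phi'\Phi'^*)$ vanishes by (10), and $\Lambda\Lambda^*=I$.

Hence $RS'=S'+\Theta\Theta^*$. Moreover $S'(\xi,\xi)=1$ on $D$, and for almost every $\xi$ we have $B^{-j}\xi\in D$ for all large $j$. By Lemma 1, $\Theta\in\mathcal P$. If $\mathcal X=\mathcal O$, every column of $\Theta(\omega)$ is a unit vector, so $\Theta\in\mathcal O$.

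**Step 5: continuity.** Let $(t_k,\lambda^k)\to(t,\lambda)$ with $t>0$. Say that a quantity *stabilizes* if, for all large $k$, it equals its value at $(t,\lambda)$. Discard the null set where $\theta=t$ or where $u$ equals a partial sum of $\lambda$.

At each remaining point, the quantities
$$1_E(\omega),\quad\rho(\omega),\quad\alpha(\omega),\quad c(\omega),\quad 1_Z(\xi),\quad 1_Y(y),\quad M'(\omega),\quad\Lambda(\omega)$$
stabilize, in this order. Each is determined by finitely many strict inequalities and finitely many values of the earlier quantities. For $1_Z$ we use that $B^j\xi\notin U$ for large $j$.

Next consider one step of a chain in Lemma 4(2). A point $y$ has a $\sigma$-preimage exactly when $y=(p\zeta,1)$ with $\zeta\in Z$ and the orbit of $\zeta$ contains a point $\kappa(y')$ with $y'\in Y$. There is at most one candidate $\zeta\in U$ and at most one candidate $y'\in\mathbb T\times\mathbb N$, and neither depends on the parameters. So each step stabilizes. Almost every chain at $(t,\lambda)$ is finite, so $1_C(y)$ and $w(y)$ stabilize almost everywhere.

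By (11), $\Theta(\omega)$ is computed from finitely many of these data, so it stabilizes almost everywhere. Dominated convergence gives (a).

**Step 6: $\|\Theta-\Psi^\sharp\|\to0$ as $t\to0$, uniformly in $\lambda$.** Put $f=d-c$, a nonnegative integrable integer-valued function. Off $E$, (9) and (10) give
$$f^+=\max(0,\,d^+-c-L)\le f .$$
On $E$ we have $f^+=d^+\le\bar d+L$. By (1), $q\int f\le\int f+\delta$, so $\int f\le\delta$. Therefore
$$|\{\omega:\omega\text{ is not intact}\}|\le2\delta. \tag{12}$$

Suppose $p\xi$ is intact. Let $j\ge1$ be least with $pB^{-j}\xi\in E$, and put $\zeta=\zeta(\xi)=B^{-j}\xi$. The points $pB^{-i}\xi$ with $0\le i<j$ are intact, and $c(p\zeta)=d(p\zeta)$. Along this path, (9) and (11) use the same matrices. So there is a matrix $\Pi_\xi$, a product of blocks of these matrices, such that
$$\Psi^\sharp[\xi]=\Phi[\zeta]\,\Pi_\xi,\qquad\Theta[\xi]=\Phi'[\zeta]\,\Pi_\xi. \tag{13}$$
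If $\zeta\in Z\cap W$, then $w(p\zeta,1)=\zeta$, and the choice of $\Lambda$ gives $\Phi'[\zeta]=\Phi[\zeta]$. Thus $\Theta[\xi]=\Psi^\sharp[\xi]$ on the set
$$G=\{\xi:\ p\xi\text{ is intact and }\zeta(\xi)\in Z\cap W\}.$$

We claim that $\|\Theta(\omega)\|_{HS}\le\|\Psi^\sharp(\omega)\|_{HS}$ at every intact $\omega$. If $\mathcal X=\mathcal O$, both sides equal $\sqrt L$. If $\mathcal X=\mathcal P$, then $W=Z$ and $\Phi'[\zeta(\xi)]=0$ whenever $\zeta(\xi)\notin Z$. By (13), each row of $\Theta(\omega)$ is then either zero or the corresponding row of $\Psi^\sharp(\omega)$. This proves the claim.

With (12), the claim gives $\|\Theta\|^2\le\|\Psi^\sharp\|^2+2L\delta$. Subtracting the equal contributions of $G$, we get $\int_{G^c}|\Theta[\xi]|^2\le\int_{G^c}|\Psi^\sharp[\xi]|^2+2L\delta$. Hence
$$\|\Theta-\Psi^\sharp\|^2\le4\int_{G^c}\sum_a|\Psi_a[\xi]|^2\,d\xi+4L\delta. \tag{14}$$

The integrand in (14) is a fixed integrable function, and the sets $K_N=B^NU\setminus B^{-N}U$ exhaust $\mathbb R^n\setminus\{0\}$. So it suffices to show that $|K_N\setminus G|=O(\delta)$ for each fixed $N$, uniformly in $\lambda$.

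By (12) and $|E|\le\delta$, all $\xi\in K_N$ outside a set of measure $O(\delta)$ have two properties: $p\xi$ is intact, and $pB^i\xi\notin E$ for $|i|\le N$. For such $\xi$ we have $j>N$, so $\zeta(\xi)\in U$. Also $B^i\xi\notin U$ for $i\ge N$. It follows that $\zeta(\xi)\in Z$.

If in addition $\zeta(\xi)\notin W$, then the orbit of $\xi$ meets $\kappa(C)$. So $\xi=B^i\kappa(y)$ for some $y\in C$, and $i<N$ because $\kappa(y)\notin U$. These points form a set of measure at most $\sum_{i<N}q^i|Y|\le q^N\delta$. This completes Step 6.

**Step 7: proof of (c).** Let $F_a(\omega)=\|\Psi_a(\omega)-\Psi(\omega)\|_{HS}^2$ and $G_a=\{\alpha=a\}$. Fix $\varepsilon>0$. By (2), there is an $N$, independent of $(t,\lambda)$, such that
$$\sum_a\int_{r^{-N}G_a}F_a\le\sum_a|G_a|\int F_a+\varepsilon\le\max_a\|\Psi_a-\Psi\|^2+\varepsilon .$$
We have $\alpha(\omega)=\alpha(r^N\omega)$ outside $\bigcup_{i=1}^Nr^{-i}E$, a set of measure at most $N\delta$. So for small $t$, uniformly in $\lambda$,
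$$\|\Psi^\sharp-\Psi\|^2=\sum_a\int_{G_a}F_a\le\max_a\|\Psi_a-\Psi\|^2+2\varepsilon .$$
Together with Step 6, this proves (c). ∎

## 5. Proof of Theorem A

### 5.1. $\mathcal X$ is an absolute retract

Let $X_0$ be a nonempty closed subset of a metric space $X$, and let $f:X_0\to\mathcal X$ be continuous. We extend $f$ to $X$ by Dugundji's method [Du], with Proposition 5 in place of convex combinations.

As in that method, choose a locally finite partition of unity $(\lambda_a)_{a\in I}$ on $X\setminus X_0$ and points $z_a\in X_0$ such that
$$\lambda_a(z)>0\ \Longrightarrow\ \operatorname{dist}(z,z_a)\le2\operatorname{dist}(z,X_0).$$
Order $I$ linearly, put $\Psi_a=f(z_a)$, and fix filter data for each $\Psi_a$. Let $I(z)=\{a:\lambda_a(z)>0\}$, and form $\Theta_{t,\lambda(z)}$ from the list $(\Psi_a)_{a\in I(z)}$. By (a), (b) and local finiteness, this is continuous on $(0,1]\times(X\setminus X_0)$.

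Each point of $X\setminus X_0$ has a neighbourhood on which only finitely many sets $I(z)$ occur and $\operatorname{dist}(z,X_0)$ is bounded away from zero. By (c), there is a threshold $\tau\in(0,1]$ such that, on this neighbourhood and for all $t\le\tau$,
$$\|\Theta_{t,\lambda(z)}-\Psi_{a'}\|\le\operatorname{diam}\{\Psi_a:a\in I(z)\}+\operatorname{dist}(z,X_0)\qquad(a'\in I(z)). \tag{15}$$
Average these thresholds using a partition of unity subordinate to the neighbourhoods. This gives a continuous function $t(z)\in(0,1]$. At each $z$ it is at most one of the thresholds valid at $z$, so (15) holds with $t=t(z)$.

Define $f(z)=\Theta_{t(z),\lambda(z)}$ for $z\notin X_0$. This is continuous off $X_0$. If $z\to z_0\in X_0$, then all $z_a$ with $a\in I(z)$ lie within $3\operatorname{dist}(z,z_0)$ of $z_0$. The corresponding $\Psi_a$ therefore tend to $f(z_0)$ uniformly, and (15) gives $f(z)\to f(z_0)$.

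So $\mathcal X$ is an absolute retract. **Taking $X=[0,1]$ and $X_0=\{0,1\}$ shows that $\mathcal O$ and $\mathcal P$ are path-connected.** Taking $X=\mathcal X\times[0,1]$ and $X_0=\mathcal X\times\{0,1\}$ shows that they are contractible.

### 5.2. $\mathcal X$ is homeomorphic to $\ell^2$

Let $\mathbf Q$ be the Hilbert cube. We use the following theorem.

**Toruńczyk's theorem [T].** *A separable, completely metrizable absolute retract $\mathcal X$ is homeomorphic to $\ell^2$ if it has the following property. For every open cover $\mathcal U$ of $\mathcal X$ and all continuous maps $f_k:\mathbf Q\to\mathcal X$, $k\in\mathbb N$, there are continuous maps $g_k:\mathbf Q\to\mathcal X$, with $g_k$ being $\mathcal U$-close to $f_k$, whose images form a discrete family in $\mathcal X$.*

*Complete metrizability.* The left side of (4) is a continuous map from $\mathcal H$ to $L^1(\mathbb R^n)$, so (4) is a closed condition. By Fatou's lemma, so is the condition that the sum in (3) is at most 1 almost everywhere. Given this, (3) holds if and only if the integral of that sum over $\Omega$ exceeds $|\Omega|-1/k$ for every $k$. These conditions are open, again by Fatou's lemma. So $\mathcal P$ is a $G_\delta$ subset of $\mathcal H$, and $\mathcal O$ is closed in $\mathcal P$. Both are therefore separable and completely metrizable.

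*The approximation property.* Note that $0\notin\mathcal X$. Given $\mathcal U$, choose a continuous $\gamma:\mathcal X\to(0,1]$ such that, for each $F\in\mathcal X$, the closed ball in $\mathcal X$ of radius $\gamma(F)\|F\|$ about $F$ lies in a member of $\mathcal U$.

Let $s_\nu(\omega)=\operatorname{sign}\sin(2\pi\nu u(\omega))$. By Lemma 1, multiplication by a unimodular function of $\omega$ preserves $\mathcal X$. For $x\in\mathbf Q$ and $F=f_k(x)$, put
$$g_k(x)=e^{i\gamma(F)s_{\nu_k}}F=\cos\gamma(F)\,F+i\sin\gamma(F)\,s_{\nu_k}F .$$
Then $\|g_k(x)-F\|\le\gamma(F)\|F\|$, so $g_k$ is $\mathcal U$-close to $f_k$.

We choose the integers $\nu_k$ inductively. Fix a dense sequence $(h_i)$ in $\mathcal H$, and consider the compact set
$$\mathcal K_k=f_k(\mathbf Q)\cup\{h_1,\dots,h_k\}\cup\bigcup_{i<k}g_i(\mathbf Q).$$
As $\nu\to\infty$, $\langle F',s_\nu F\rangle\to0$ uniformly for $F,F'\in\mathcal K_k$. So for $\nu_k$ large enough, all $F=f_k(x)$ and $F'\in\mathcal K_k$ satisfy
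$$|\langle g_k(x)-F',\,s_{\nu_k}F\rangle|\ge\tfrac12\sin\gamma(F)\,\|F\|^2 .$$
Hence
$$\operatorname{dist}(g_k(x),\mathcal K_k)\ge\tfrac14\gamma(F)\|F\|>0. \tag{16}$$
In particular, the compact sets $g_k(\mathbf Q)$ are pairwise disjoint.

Suppose that $g_{k_i}(x_i)\to\Psi\in\mathcal X$ with $k_i\to\infty$, and put $F_i=f_{k_i}(x_i)$. Since $(h_i)$ is dense, the left side of (16) tends to zero, and so $\gamma(F_i)\|F_i\|\to0$. Then $F_i\to\Psi$, which gives $\gamma(\Psi)\|\Psi\|=0$, a contradiction.

The images thus form a locally finite family of disjoint compact sets, which is a discrete family. Theorem A follows. ∎

## 6. Proof of Theorem B

Here we write elements of $\mathcal H$ as tuples $F=(F_l)$ of functions of the frequency $\xi$.

**Construction.** Let $Y=\mathbb T\times\{1,\dots,L\}$ and $s\in(0,1]$. Let $x_l$ be the centre of $Q_l$, and let $\kappa_s(\omega,l)$ be the point over $\omega$ in the cube $x_l/s+[-\frac12,\frac12)^n$. This cube lies in $s^{-1}Q_l$. So $\kappa_s$ is a lift whose range is thin and misses $s^{-1}U\supset U$.

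Apply Lemma 4 with $\kappa_s$ and $Z=s\Omega$, obtaining $C_s$ and $w_s$. Let $\Xi_s\in\mathcal O$ be the tuple of indicator functions of the sets $w_s(\mathbb T\times\{l\})$. Let $D_s$ be the union of the dilation orbits through $w_s(Y\setminus C_s)$. Let $\chi_{s,l}$ be the indicator function of
$$\{\xi\in D_s:\ (p\xi,l)\in C_s,\ \ s<|\xi|<1/s\}.$$
Define $\Gamma_0(F)=F$ and, for $s>0$,
$$\Gamma_s(F)=s\,\Xi_s+F^{(s)},\qquad F^{(s)}_l=\chi_{s,l}\,\frac{F_l}{1+s|F_l|}.$$

**The Riesz property.** After taking Fourier series in the translation index, the synthesis operator of a tuple $G$ becomes
$$(T_Gf)(\xi)=\sum_{j,l}q^{-j/2}f_j(pB^{-j}\xi,l)\,G_l(B^{-j}\xi),\qquad f=(f_j)\in\ell^2(\mathbb Z;L^2(Y)).$$
We have $G\in\mathcal R$ if and only if $T_G$ is a bounded invertible operator onto $L^2(\mathbb R^n)$.

Let $\mathcal N$ be the subspace of those $f$ for which every $f_j$ is supported in $Y\setminus C_s$. The operator $T=T_{\Xi_s}$ is unitary and maps $\mathcal N$ onto $L^2(D_s)$.

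The operator $T'=T_{F^{(s)}}$ is bounded, because $F^{(s)}$ is bounded and supported in a compact subset of $\mathbb R^n\setminus\{0\}$. By the choice of $\chi_{s,l}$, it vanishes on $\mathcal N$ and has range in $L^2(D_s)$. Hence $(T^*T')^2=0$, and
$$T_{\Gamma_s(F)}=T(sI+T^*T')$$
is invertible.

**Continuity.** Each $\Gamma_s$ is 1-Lipschitz in $F$, so it suffices to prove continuity in $s$ for fixed $F$.

Let $s_k\to s>0$. Since $\Omega$ and the cubes have null boundaries, $1_{s\Omega}(\xi)$ and $\kappa_s(y)$ stabilize almost everywhere, in the sense of Step 5. The $L$ cubes stay in a compact subset of $\mathbb R^n\setminus\{0\}$, which each dilation orbit meets finitely often. So each step of a chain in Lemma 4(2) stabilizes. It follows that $1_{C_s}$, $w_s$ and $\chi_{s,l}$ stabilize almost everywhere. Since lifts preserve measure, $\Xi_{s_k}\to\Xi_s$. By dominated convergence, $F^{(s_k)}\to F^{(s)}$.

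Now let $s\to0$, and let $K\subset\mathbb R^n\setminus\{0\}$ be compact. We have $|Y\setminus C_s|\le|s\Omega|\to0$. Almost every point of $K\setminus D_s$ has the form $B^{-i}\kappa_s(y)$. Since $\kappa_s(y)\notin s^{-1}U$, we must have $i\ge i(s)$, where $i(s)\to\infty$. So
$$|K\setminus D_s|\le L\sum_{i\ge i(s)}q^{-i}\to0 .$$
Thus $\chi_{s,l}\to1$ locally in measure, and $F^{(s)}\to F$. Since $\|s\Xi_s\|=s\sqrt L$, we conclude that $\Gamma_s(F)\to F$.

This proves that $\Gamma$ is continuous and that $\mathcal R$ is dense. Finally, $(s,F)\mapsto\Gamma_s((1-s)F)$ contracts $\mathcal R$ within itself to the point $\Gamma_1(0)$. ∎
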